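\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{theorem}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Ht}{\mathbf{h}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}

\title[The dynamical Mordell--Lang problem in higher rank]{Critical divisors, Vojta's inequality, and the dynamical Mordell--Lang problem in higher rank}
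\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Mordell--Lang theorem for products of orbits of endomorphisms of complex projective spaces of any dimension, under hypotheses on the critical divisors that hold for very general maps. We also show that if an orbit of such a map meets an orbit of any other nonlinear endomorphism in a Zariski dense set, then the two maps have a common iterate. The Diophantine input is Vojta's height inequality, of which a proof has recently been released.
\end{abstract}

\maketitle

\section{Introduction}

For $i=1,\dots,m$, let $f_i$ be an endomorphism of degree $d_i\ge2$ of the complex projective space $X_i=\bP^{N_i}$, and let $\cO_{f_i}(x_i)=\{f_i^n(x_i):n\in\N\}$ be the orbit of a point $x_i\in X_i(\C)$. To a closed subvariety $V\subset X_1\times\cdots\times X_m$ we attach the return set
$$S(V)=\{(n_1,\dots,n_m)\in\N^m:(f_1^{n_1}(x_1),\dots,f_m^{n_m}(x_m))\in V\}.$$
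The dynamical Mordell--Lang conjecture of Ghioca and Tucker \cite{GT} predicts that $S(V)$ meets the diagonal of $\N^m$ in finitely many points and arithmetic progressions. That conjecture is modeled on the Mordell--Lang theorem for groups of rank one. For groups of higher rank the analogue concerns all of $S(V)$, and it is a case of a question of Ghioca, Tucker and Zieve \cite{GTZ2}.

\begin{question}\label{question}
Is $S(V)$ a finite union of translates of finitely generated submonoids of $\N^m$?
\end{question}

Already the diagonal of $\bP^1\times\bP^1$ is difficult. Ghioca, Tucker and Zieve \cite{GTZ1,GTZ2} showed that two nonlinear polynomials with orbits of infinite intersection have a common iterate. This was extended to tame rational functions by Pakovich \cite{Pak}, and to all rational functions in \cite{Int}. Abboud \cite{Ab} treated loxodromic automorphisms of affine surfaces. For arbitrary commuting maps the analogous question has a negative answer \cite{SY}. In rank one, the conjecture of \cite{GT} is known for \'etale maps \cite{BGT}, for products of maps of curves \cite{Zh}, and for a single generic endomorphism of $\bP^N$ \cite{Fa}. Here \emph{generic} means that the ratios of the coefficients to one of them are algebraically independent over $\Q$.

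The results on intersections of orbits in $\bP^1$ rest on the theorems of Siegel and Faltings, and those in rank one rest on $p$-adic interpolation, to which ramification is an obstacle. In this paper we make use of the ramification, and we allow all dimensions and all ranks. We write $R_f$ for the ramification divisor of $f$.

\begin{definition}\label{admissible}
An endomorphism $f$ of $\bP^N$ of degree at least $2$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] no irreducible component of $R_f$ is preperiodic; and
\item[(A2)] no nonempty Zariski closed set $Z\ne\bP^N$ satisfies $f^{-1}(Z)=Z$.
\end{enumerate}
It is \emph{simply ramified} if $R_{f^j}$ is reduced for every $j\ge1$.
\end{definition}

Generic endomorphisms have both properties, in every dimension and degree (Lemma~\ref{generic}). Our first result carries the theorem of Ghioca, Tucker and Zieve to higher dimension. Note that the second map is arbitrary.

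\begin{theorem}\label{intersection}
Let $f$ be an admissible endomorphism of $\bP^N$, and let $g$ be any endomorphism of $\bP^N$ of degree at least $2$. If $\cO_f(x)\cap\cO_g(y)$ is Zariski dense for some $x,y\in\bP^N(\C)$, then $f^a=g^b$ for some positive integers $a$ and $b$.
\end{theorem}

Our main result says that all algebraic relations among dense orbits come from periodic correspondences between two of the factors.

\begin{theorem}\label{structure}
Let $f_1,\dots,f_m$ be admissible and simply ramified. Let $V\subset\prod X_i$ be an irreducible subvariety that dominates each $X_i$ and has Zariski dense intersection with $\prod\cO_{f_i}(x_i)$. Then there is a partition of $\{1,\dots,m\}$ into sets $I$ such that $V=\prod_IV_I$, where each $V_I\subset\prod_{i\in I}X_i$
\begin{enumerate}
\item is generically finite over $X_i$ for every $i\in I$; and
\item is mapped onto itself by $(f_i^{a_i})_{i\in I}$, for some positive integers $a_i$.
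\end{enumerate}
\end{theorem}

For these maps, therefore, the rank one case of Question~\ref{question} for dense orbits implies the general case.

\begin{theorem}\label{return}
Let $f_1,\dots,f_m$ be admissible and simply ramified, and assume that every infinite subset of $\cO_{f_i}(x_i)$ is Zariski dense in $X_i$, for each $i$. Then for every closed subvariety $V$, the set $S(V)$ is a finite union of sets
$$\vec n+\N\vec a_1+\cdots+\N\vec a_r,$$
where the vectors $\vec a_1,\dots,\vec a_r\in\N^m$ have disjoint supports. In particular, this holds for all $x_1,\dots,x_m$ and all $V$ when each $f_i$ is generic.
\end{theorem}

No independence between the different maps is assumed; for instance, they may all be equal. Restricting to the diagonal of $\N^m$ gives the conjecture of \cite{GT} for $f_1\times\cdots\times f_m$. Also, by \cite{Fa}, when $f$ is generic one may replace ``Zariski dense'' by ``infinite'' in Theorem~\ref{intersection}.

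Two limitations should be stated. First, we do not prove the conjecture of \cite{GT} in general: for a single factor it is an input to Theorem~\ref{return}. Second, all three theorems depend on Vojta's inequality, Theorem~\ref{vojta} below. We quote it from the recent preprint \cite{OAI} and use nothing from its proof. A reader who prefers to do so may regard our theorems as consequences of Vojta's conjecture.

The method is as follows. A late point of an orbit has a long chain of rational preimages. Along that chain, the heights with respect to the ramification divisor add up to the anticanonical height of the point, so the orbit uses all the room that Vojta's inequality allows. A further algebraic relation costs a definite amount of room. It can therefore hold only if the critical divisors of two of the maps are matched with each other at a positive proportion of the levels of the chain, and such a matching forces a periodic correspondence. Applying a Diophantine inequality after pulling back by an iterate is an idea of Silverman \cite{Si1}, which has been combined with Vojta's conjecture by Yasufuku \cite{Ya} and Matsuzawa \cite{Ma}, among others. Our limiting heights are an instance of the globally valued fields of \cite{GVF}.

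Section~\ref{heights} sets up these heights. Section~\ref{correspondences} treats correspondences and proves Theorem~\ref{intersection}. Theorem~\ref{structure} is proved in Section~\ref{independent}, and Theorem~\ref{return} in Section~\ref{returns}.

\begin{notation}
The set $\N$ contains $0$, and all projective spaces have positive dimension. The degree of a rational map of projective spaces is the degree of the coprime forms that define it. Thus $\deg R_f=(N+1)(d-1)$ for an endomorphism $f$ of $\bP^N$ of degree $d$, and $R_{f^j}=\sum_{t<j}(f^t)^*R_f$. A \emph{critical component} of $f$ is an irreducible component of $R_f$. We write $h$ for the absolute logarithmic Weil height and $K_W$ for a canonical divisor of $W$. A sequence of points of a variety over a field $F$ is \emph{generic} if each proper closed subset defined over $F$ contains only finitely many of its terms.
\end{notation}

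\section{Limiting heights}\label{heights}

For an algebraic point $P$, let $\delta(P)$ be the logarithm of the absolute discriminant of $\Q(P)$, divided by $[\Q(P):\Q]$. The following statement is the case of empty boundary in Vojta's conjecture \cite{Vo}.

\begin{theorem}[\cite{OAI}]\label{vojta}
Let $\mathcal W$ be a smooth integral projective variety over a number field, let $A$ be an ample divisor, and let $r\ge1$ and $\varepsilon>0$. Then there is a proper closed subset $Z\subset\mathcal W$ such that
$$h_{K_{\mathcal W}}(P)\le\delta(P)+\varepsilon h_A(P)+O(1)$$
for all algebraic points $P\notin Z$ of degree at most $r$.
\end{theorem}

Throughout this section, $V\subset\prod X_i$ is irreducible, dominates each $X_i$, and has Zariski dense intersection with $\prod\cO_{f_i}(x_i)$. Let $k_0\subset\C$ be a finitely generated field over which $V$, the $f_i$ and the $x_i$ are defined, and let $k$ be its algebraic closure in $\C$. Choose a normal affine $\Q$-variety $B$ with function field $k_0$ and a finite surjection $B\to\bA^s_\Q$. We only consider points $b\in B(\Qbar)$ that lie over some $\tau\in\Q^s$, and we put $h(b)=h(\tau)$. These points have bounded degree, and $\delta(b)=O(1+h(b))$.

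Choose a generic sequence $Q_1,Q_2,\dots$ of distinct points of $V$ in $\prod\cO_{f_i}(x_i)$, and write $Q_\mu=(f_i^{n_i(\mu)}(x_i))_i$. Since $V$ dominates each factor, $n_i(\mu)\to\infty$ for each $i$. Let $B_0\subset B$ be a dense open set over which the $f_i$ and $x_i$ extend to morphisms, and let $\cV$ be the closure of $V$ in $B\times\prod X_i$.

\begin{lemma}\label{specialize}
There are $\mu_\nu\to\infty$ and $b_\nu\in B_0$ such that $(b_\nu,Q_{\mu_\nu}(b_\nu))$ is a generic sequence in $\cV$, and such that the numbers $H_\nu=h(Q_{\mu_\nu}(b_\nu))$ satisfy $(1+h(b_\nu))/H_\nu\to0$.
\end{lemma}

Here the height of a tuple is the largest height of its entries. When $k_0$ is a number field, the lemma is immediate from Northcott's theorem.

\begin{proof}
Let $Z\subset\cV$ be a proper closed subset containing the fibers over $B\setminus B_0$, and let $c>0$. By a diagonal argument, it is enough to find $\mu\ge c$ and $b$ with $(b,Q_\mu(b))\notin Z$ and $h(Q_\mu(b))>c(1+h(b))$. Suppose that there are none. Work in a standard affine chart of $\prod X_i$, and let $F$ be a nonzero regular function on the corresponding part of $\cV$ that vanishes on $Z$. After discarding finitely many $\mu$, each $Q_\mu$ lies in the chart and $F(Q_\mu)\ne0$.

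Let $\gamma\in\Q(\bA^s)$ be a coefficient of the characteristic polynomial, over $\Q(\bA^s)$, of a coordinate of $Q_\mu$. Then $h(\gamma(\tau))\le c'(1+h(\tau))$ for all $\tau\in\Q^s$ outside a proper closed set, with $c'$ independent of $\mu$. Restricting to a general line gives $\deg\gamma\le c'$. Thus the coordinates of the $Q_\mu$ have bounded geometric height in $k_0$. The same then holds for $F(Q_\mu)$ and for the coordinates of $Q_\mu-Q_{\mu'}$, so the norms of these elements have bounded degree.

Call $b$ good for $\mu$ if the coordinates of $Q_\mu$ are regular at $b$ and $F(Q_\mu)$ does not vanish at $b$. A nonzero polynomial of bounded degree cannot vanish on a fixed, sufficiently large grid in $\Z^s$. Hence there is a finite set $G$ of points $b$ such that, for any $\mu\ne\mu'$, some $b\in G$ is good for both and satisfies $Q_\mu(b)\ne Q_{\mu'}(b)$. But the values $Q_\mu(b)$ with $b\in G$ good for $\mu$ have bounded height and degree, so they form a finite set. This contradicts the pigeonhole principle.
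\end{proof}

Fix a nonprincipal ultrafilter on the indices $\nu$, and let $\Qbar^*$ be the resulting ultrapower of $\Qbar$. Evaluation at the $b_\nu$ embeds $k_0$ in $\Qbar^*$; extend this embedding to $k$. For $j\ge0$, the specializations of $f_i^{n_i(\mu_\nu)-j}(x_i)$ at $b_\nu$ define a point $\eta_{i,j}\in X_i(\Qbar^*)$. We have
$$f_i(\eta_{i,j+1})=\eta_{i,j},$$
and $(\eta_{1,0},\dots,\eta_{m,0})$ is a generic point of $V$ over $k$.

For any $j_1,\dots,j_m$, the locus over $k$ of $(\eta_{i,j_i})_i$ is a component of the preimage of $V$ under $(f_i^{j_i})_i$. \emph{This locus is defined over $k_0$.} Indeed, a $k_0$-component of the preimage that is not geometrically irreducible has no dense set of $k_0$-points. So for large $\mu$ the point $(f_i^{n_i(\mu)-j_i}(x_i))_i$ lies on a geometrically irreducible component, and the ultrafilter selects one of these.

Let $\Lambda$ be the field generated over $k$ by all the $\eta_{i,j}$. A \emph{model} is a smooth projective $k$-variety $W$ with a $k$-embedding $k(W)\subset\Lambda$. Morphisms of models are required to respect the embeddings. We write $X_{i,j}$ for the model $\bP^{N_i}$ with generic point $\eta_{i,j}$, so that $X_{i,0}=X_i$.

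Let $D$ be a divisor on a model $W$. Descend both to a finite extension $k_1$ of $k_0$, and spread them out to a smooth projective $\Q$-variety $\mathcal W$ fibered over a variety with function field $k_1$. The embedding of $k(W)$ gives points $P_\nu\in\mathcal W(\Qbar)$, which avoid any given proper closed subset for almost all $\nu$ in the sense of the ultrafilter. They have bounded degree, and $\delta(P_\nu)=O(1+h(b_\nu))$. Put
$$\Ht(D)=\lim_\nu h_D(P_\nu)/H_\nu.$$
Divisors of $\mathcal W$ that miss the generic fiber have height $O(1+h(b_\nu))$ at $P_\nu$, so $\Ht(D)$ does not depend on the spreading out. By the standard properties of heights, $\Ht$ is finite and additive, respects linear equivalence and pullback by morphisms of models, and is nonnegative on effective divisors. If $\lambda_i$ is the value of $\Ht$ on a hyperplane of $X_i$, then $\max_i\lambda_i=1$, and the value on a hyperplane of $X_{i,j}$ is $d_i^{-j}\lambda_i$. Theorem~\ref{vojta} gives
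\begin{equation}\label{K}
\Ht(K_W)\le0\quad\text{for every model }W.
\end{equation}

We will compare \eqref{K} with two lower bounds.

\begin{lemma}\label{adjoint}
Let $W$ be a smooth projective variety.
\begin{enumerate}
\item[(a)] Let $W\to\prod\bP^{N_i}$ be generically finite onto its image, and let $L_i$ be the pullback of a hyperplane of $\bP^{N_i}$. Then $K_W+\sum(N_i+1)L_i$ has a nonzero section. If the general fiber of $W$ over its image in $\prod_{i\ge2}\bP^{N_i}$ has dimension less than $N_1$, then the coefficient $N_1+1$ may be replaced by $N_1$.
\item[(b)] Let $W\to\bP^N$ be dominant and generically finite of degree at least $2$, and let $L$ be the pullback of a hyperplane. Then $K_W+NL$ has a nonzero section.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a transcendence basis of the function field of $W$ among the affine coordinates, taking as few as possible from the first factor. The wedge product of the differentials of $r$ affine coordinates of $\bP^N$ is a section of $\Omega^r(r+1)$. The wedge product over the whole basis gives the required section.

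(b) If $N=1$, this follows from the Riemann--Roch theorem. If $N\ge2$, a general $L$ is smooth and irreducible. By Kawamata--Viehweg vanishing, every section of $K_L+(N-1)L|_L$ lifts to a section of $K_W+NL$, and we conclude by induction.
\end{proof}

For a nonzero ideal sheaf $\fa$ on a model $W$, put $\Ht(\fa)=\Ht(E)$, where $\cO(-E)$ is the inverse image of $\fa$ on any model over $W$ on which it becomes invertible. Call a proper closed set $Z\subset W$ \emph{negligible} if its ideal has height zero. Equivalently, $\Ht$ vanishes on every prime divisor that maps into $Z$, on every model over $W$. Closed subsets, finite unions and preimages of negligible sets are negligible. The next lemma is a form of Silverman's bound for greatest common divisors \cite{Si2}.

\begin{lemma}\label{gcd}
Let $\fa$ be a nonzero ideal sheaf on a model $W$. Suppose that, outside a negligible set, the zero locus of $\fa$ has codimension at least $2$ and $\fa$ has order at most $M$ at each point. Then $\Ht(\fa)\le-2M\,\Ht(K_W)$.
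\end{lemma}

\begin{proof}
On a log resolution $W'\to W$, write $\sum a_EE$ for the divisor of $\fa$ and $K_{W'/W}=\sum\kappa_EE$. Suppose that $a_E>0$ and that $E$ does not map into the negligible set. Then $E$ is exceptional, so $\kappa_E\ge1$. The log canonical threshold of an ideal is at least the inverse of its order \cite[\S9.5]{La}, so $a_E\le M(\kappa_E+1)\le2M\kappa_E$. Hence $\Ht(\fa)\le2M(\Ht(K_{W'})-\Ht(K_W))$, and we apply \eqref{K} to $W'$.
\end{proof}

\begin{lemma}\label{codim}
Suppose that $f_1$ satisfies {\rm(A2)}.
\begin{enumerate}
\item[(a)] Every closed subset of $X_{1,j}$ of codimension at least $2$ is negligible.
\item[(b)] If $V$ dominates $X_1\times X_2$, then $D\times D'$ is negligible in $X_1\times X_2$ for all hypersurfaces $D\subset X_1$ and $D'\subset X_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a hypersurface $D\subset X_1$, let $M_j$ be the largest multiplicity of $(f_1^j)^*D$ at a point. Dinh and Sibony \cite[Theorem 1.1]{DS} prove that $d_1^{-j}(f_1^j)^*[D]$ converges to a multiple of the Green current, provided that $D$ contains no component of a certain totally invariant proper algebraic set. That set is empty by (A2). The Green current has continuous potentials, and Lelong numbers are upper semicontinuous in the current and the point jointly. Hence $M_j=o(d_1^j)$.

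For (b), apply Lemma~\ref{gcd} on $X_{1,j}\times X_{2,l}$ to the pullback of the ideal $\fa$ of $D\times D'$. This gives
$$\Ht(\fa)\le2M_j\bigl((N_1+1)d_1^{-j}+(N_2+1)d_2^{-l}\bigr),$$
and we let $l\to\infty$ and then $j\to\infty$. For (a), after shifting indices we may suppose that the set lies in $X_1$. Choose $D$ containing it, and argue in the same way on $X_{1,j}$.
\end{proof}

\section{Correspondences}\label{correspondences}

In this section $m=2$. We write $f,d,N,X_j,\eta_j,\lambda$ for $f_1,d_1,N_1,X_{1,j},\eta_{1,j},\lambda_1$, and $g,e,Y_l,\theta_l,\lambda'$ for $f_2,d_2,X_{2,l},\eta_{2,l},\lambda_2$. The first proposition concerns one factor only, and holds for any $m$.

\begin{proposition}\label{cover}
Suppose that $f$ is admissible and $\lambda>0$. Then every finite extension of $k(\eta_0)$ inside $\Lambda$ is contained in some $k(\eta_j)$.
\end{proposition}

\begin{proof}
Let $F$ be such an extension, and let $Z\subset X_0$ be a hypersurface outside which it is unramified. By (A1) there is $j$ such that $f^t(C)\not\subset Z$ for all $t>j$ and all critical components $C$. For $J>j$, choose models $W$ and $W'$ of $F(\eta_j)$ and $F(\eta_J)$, with morphisms $\pi:W\to X_j$, $\pi':W'\to X_J$ and $\rho:W'\to W$.

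Let $R$ be the ramification divisor of $f^{J-j}:X_J\to X_j$, and let $E$ be a component of $\pi'^*R$. If $\pi'(E)$ has codimension at least $2$, then $\Ht(E)=0$ by Lemma~\ref{codim}. Otherwise the image of $E$ in $X_0$ is some $f^t(C)$ with $t>j$. Then $\pi'$ is unramified along $E$ and $\pi$ is unramified along the divisor $\rho(E)$, so $E$ has the same coefficient in $K_{W'}-\rho^*K_W$ as in $\pi'^*R$. Since $K_{W'}-\rho^*K_W$ is effective, we get
$$0\ge\Ht(K_{W'})\ge\Ht(K_W)+\Ht(R)=\Ht(K_W)+(N+1)(d^{-j}-d^{-J})\lambda.$$
Letting $J\to\infty$ gives $\Ht(K_W)\le-(N+1)d^{-j}\lambda$. If $\deg\pi\ge2$, then Lemma~\ref{adjoint}(b) gives $\Ht(K_W)\ge-Nd^{-j}\lambda$. Hence $\pi$ is birational.
\end{proof}

\begin{proposition}\label{periodic}
Suppose that $V$ is generically finite over both factors and that $f$ is admissible. Suppose also that $g$ is admissible or that $V$ is the diagonal of $\bP^N\times\bP^N$. Then $(f^a,g^b)(V)=V$ for some positive integers $a,b$ with $d^a=e^b$.
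\end{proposition}

\begin{proof}
Both hyperplane classes are big on $V$, so $\lambda$ and $\lambda'$ are both positive. We have $k(\eta_0)\subset k(\theta_l)$ for some $l$, by Proposition~\ref{cover} if $g$ is admissible, and with $l=0$ in the diagonal case. It suffices to treat the locus of $(\eta_0,\theta_l)$ in place of $V$. So we shift indices and assume that $k(\eta_0)\subset k(\theta_0)$.

By Proposition~\ref{cover}, for each $l$ there is a least $j=j(l)$ with $k(\theta_l)\subset k(\eta_j)$. Let $\psi_l:X_j\dashrightarrow Y_l$ be the corresponding rational map. Its graph is the locus of $(\eta_j,\theta_l)$, so it is defined over $k_0$. Its indeterminacy locus is negligible, whence
\begin{equation}\label{degree}
e^{-l}\lambda'=(\deg\psi_l)\,d^{-j(l)}\lambda.
\end{equation}
In particular $j(l)\to\infty$.

The map $\psi_l$ contracts no divisor. In the diagonal case this holds because $g^l\circ\psi_l=f^j$. If $g$ is admissible, resolve the indeterminacy of $\psi_l$. The strict transform of a prime divisor of $X_j$ has positive height by Lemma~\ref{codim} for $f$, whereas a contracted divisor has height zero by the same lemma for $g$.

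\begin{claim}\label{bounded}
The degrees of the maps $\psi_l$ are bounded.
\end{claim}

\begin{proof}[Proof of Claim~\ref{bounded}]
We may assume that $j=j(l)>j(0)$. Then $k(\eta_{j-1},\theta_l)$ is a nontrivial extension of $k(\eta_{j-1})$ inside $k(\eta_j)$. As $\bP^N$ is simply connected, purity of the branch locus gives a prime divisor $C\subset X_j$ such that this extension is ramified at the valuation $\ord_C$. In particular $C$ is a critical component of $f$. Because $k(\theta_0)\subset k(\eta_{j-1})$, the extension $k(\theta_l)/k(\theta_0)$ is also ramified at $\ord_C$. The center of $\ord_C$ on $Y_l$ is a divisor. Hence, for some $1\le i\le l$, its center on $Y_i$ is a critical component $C'$ of $g$.

Put $\psi=g^{l-i}\circ\psi_l$, and let $E$ be a component of $\psi^*C'$, of multiplicity $r$. Since $E$ is not contracted, it dominates $C'$. So $f^j(E)=f^j(C)$, and the ramification index of $f^j$ along $E$ is at least $2r$. It follows that $\psi^*C'$ is bounded above by the part of
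$$R_{f^j}=\sum_{t<j}(f^t)^*R_f$$
that lies over $f^j(C)$. The term of index $t$ contributes to that part only if $f^{j-t}(C'')=f^j(C)$ for some critical component $C''$. By (A1), each pair $(C,C'')$ satisfies such a relation for at most one $t$, however $j$ varies. So only terms with $t\le t_0$ contribute, where $t_0$ depends on $f$ alone, and
$$\deg\psi_l\le\deg\psi^*C'\le(1+d+\cdots+d^{t_0})\deg R_f.\qedhere$$
\end{proof}

Next we use a Moriwaki height for the field $k_0$ \cite{Mo}. It comes from a product formula, has the usual functorial properties, and satisfies Northcott's theorem. Let $\Sigma$ be a Zariski dense set of $k$-points of bounded height in the domain of $\psi_0$; points whose coordinates are roots of unity will do. We have $g^l\circ\psi_l=\psi_0\circ f^{j(l)-j(0)}$. Iterated preimages under $f$ or $g$ of a set of bounded height have bounded height. Thus the points $z\in f^{-(j(l)-j(0))}(\Sigma)$ in the domain of $\psi_l$ are Zariski dense, and the heights of $z$ and $\psi_l(z)$ are bounded independently of $l$.

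Up to a scalar, $\psi_l$ is the only tuple of forms $P$ of degree $\deg\psi_l$ that solves the linear equations $P(z)\wedge\psi_l(z)=0$ for all these $z$. By Claim~\ref{bounded} and Cramer's rule, the coefficients of $\psi_l$ have bounded height. Hence $\psi_l=\psi_{l'}$ for some $l<l'$.

Put $a=j(l')-j(l)$ and $b=l'-l$. Then $d^a=e^b$ by \eqref{degree}. The map $(f^a,g^b)$ sends the graph of $\psi_{l'}$ onto that of $\psi_l$. So it preserves this graph, and also the image $V$ of the graph under $(f^{j(l)},g^l)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intersection}]
The diagonal has Zariski dense intersection with $\cO_f(x)\times\cO_g(y)$. By Proposition~\ref{periodic} it is preserved by some $(f^a,g^b)$, which means that $f^a=g^b$.
\end{proof}

\section{Independent orbits}\label{independent}

We need two geometric lemmas. A prime divisor $E$ on a smooth variety $W$ is \emph{vertical} for a subfield $F\subset k(W)$ if $\ord_E$ is nontrivial on $F$. All subfields are assumed to contain $k$. The proof of the first lemma follows the argument of Jouanolou, Hrushovski and Cantat on invariant hypersurfaces; see \cite{Ca}.

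\begin{lemma}\label{picard}
Let $F_1$ and $F_2$ be unirational subfields of $k(W)$, both algebraically closed in $k(W)$. With finitely many exceptions, a prime divisor that is vertical for $F_1$ and for $F_2$ is vertical for $F_1\cap F_2$.
\end{lemma}

\begin{proof}
Let $Z_i$ be a smooth projective variety with function field $F_i$. Its Picard group is finitely generated. Choose a dense open set $W^\circ\subset W$ on which both maps to the $Z_i$ are smooth, with irreducible fibers. A prime divisor $E$ that meets $W^\circ$ and is vertical for both fields is, on $W^\circ$, the pullback of a prime divisor $E_i\subset Z_i$ for $i=1,2$.

Suppose that infinitely many such $E$ fail to be vertical for $F_1\cap F_2$. The combinations $\sum c_EE$ of these for which both $\sum c_EE_i$ are principal form a group of infinite rank. If $\sum c_EE_i$ is the divisor of $\varphi_i\in F_i$, then $\varphi_1/\varphi_2$ is a unit on $W^\circ$. Since $\cO(W^\circ)^*/k^*$ is finitely generated, $\varphi_1/\varphi_2$ is constant for some nonzero combination. Then $\varphi_1\in F_1\cap F_2$ has a zero or a pole along one of the $E$, which is a contradiction.
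\end{proof}

\begin{lemma}\label{fibration}
Let $f$ be an admissible endomorphism of $\bP^N$, let $C$ be a critical component, and let $F\subset k(\bP^N)$ have transcendence degree less than $N$. Then the set $T_F$ of all $t$ such that $f^t(C)$ is vertical for $F$ has density zero.
\end{lemma}

\begin{proof}
Take a counterexample $F$ of least transcendence degree $r$, so that $0<r<N$. We may assume that $F$ is algebraically closed in $k(\bP^N)$. Since $T_F$ has positive upper density, so does $T_F\cap(T_F-a)$ for some $a\ge1$. For $t$ in this intersection, the distinct divisors $f^t(C)$ are vertical for $F$ and for the relative algebraic closure $F'$ of $(f^a)^*F$. By Lemma~\ref{picard} and the minimality of $r$, we have $F=F'$. Hence $\Phi=f^a$ maps the closure of a general fiber of the fibration defined by $F$ onto another such closure.

Work over $\C$, and let $\cC$ be the closure of the family of general fibers in the Chow variety. A general point of $\bP^N$ lies on exactly one member of $\cC$. Let $Z$ be the proper closed set of points that lie on infinitely many members. If $Z$ were empty, Zariski's main theorem would give a nonconstant morphism $\bP^N\to\cC$. This is impossible because $\dim\cC=r<N$.

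Suppose that $\Phi(y)\in Z$, and let $c\in\cC$ pass through $\Phi(y)$. Choose general members $c_n\to c$ and general points $z_n\in c_n$ with $z_n\to\Phi(y)$. As $\Phi$ is open, there are $y_n\to y$ with $\Phi(y_n)=z_n$. A limit of the members through the $y_n$ passes through $y$, and $\Phi$ maps its support onto that of $c$. There are infinitely many possible supports of $c$, so $y\in Z$.

Thus $\Phi^{-1}(Z)\subset Z$, and the sets $\Phi^{-n}(Z)$ stabilize at a nonempty set $Z'$. The union of the $f^{-t}(Z')$ for $0\le t<a$ contradicts (A2).
\end{proof}

We now return to the notation of Section~\ref{heights}.

\begin{proposition}\label{minimal}
In the setting of Theorem~\ref{structure}, suppose that $V\ne\prod X_i$, but that $V$ dominates every product of $m-1$ of the factors. Then $m=2$, and $V$ is generically finite over both factors.
\end{proposition}

\begin{proof}
Order the factors so that $\lambda_1>0$, and write $f,d,N$ for $f_1,d_1,N_1$. Fix a model $W$ of $k(V)$ with morphisms $p_i:W\to X_i$, and a hypersurface $Z_i\subset X_i$ outside which $p_i$ is smooth. There are two cases.

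\emph{Case I: either $m\ge3$, or $m=2$ and $\lambda_2=0$.} Here $p_1^{-1}(D)\cap p_i^{-1}(D')$ is negligible for all hypersurfaces $D\subset X_1$ and $D'\subset X_i$ with $i\ge2$. For $m\ge3$ this is Lemma~\ref{codim}(b), and for $\lambda_2=0$ the set $p_2^{-1}(D')$ is itself negligible.

\emph{Case II: $m=2$ and $\lambda_2>0$.} Here we have a weaker statement.

\begin{claim}\label{badfibers}
In Case II, the set $p_1^{-1}(D)\cap p_2^{-1}(Z_2)$ is negligible for all but finitely many prime divisors $D\subset X_1$.
\end{claim}

We will use the following remark twice. Since $f_i$ is simply ramified, each iterate of $f_i$ is, at every point, either a local isomorphism or a \emph{fold} $(u,y)\mapsto(u^2,y)$ in analytic coordinates, once we remove from its target a closed set of codimension at least $2$. That set is negligible by Lemma~\ref{codim}(a).

\begin{proof}[Proof of Claim~\ref{badfibers}]
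Choose $l_0$ such that $f_2^l(C')\not\subset Z_2$ for all $l>l_0$ and all critical components $C'$ of $f_2$. Let $W'$ be a model of $k(\eta_{1,0},\eta_{2,l_0})$ that maps to $W$ and to $X_{2,l_0}$. For all but finitely many $D$, the map $W'\to X_1$ is smooth over the generic point of $D$, and no component of the preimage of $Z_2$ maps onto $D$. Fix such a $D$, and let $\fa$ be the sum of the pullbacks of the ideals of $D$ and $Z_2$.

For $j\ge0$ and $l\ge l_0$, let $U$ be the normalization of $W'$ in $k(\eta_{1,j},\eta_{2,l})$. The branch divisor of $X_{2,l}\to X_{2,l_0}$ meets $f_2^{-l_0}(Z_2)$ in codimension at least $2$. So over a point of the zero locus of $\fa$ outside a negligible set, each germ of $U$ is either isomorphic to the germ of $W'$, or is its double cover branched along the smooth preimage of $D$. At such points $U$ is smooth, $\fa$ has order at most $2$, and its zero locus has codimension $2$. Apply Lemmas~\ref{gcd} and \ref{adjoint}(a) to a resolution of $U$ that is an isomorphism over the smooth locus. We find that
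$$\Ht(\fa)\le4\bigl((N_1+1)d_1^{-j}+(N_2+1)d_2^{-l}\bigr),$$
and the right side tends to $0$.
\end{proof}

Let $t\ge1$, and let $C$ be a critical component of $f$. In Case II, call the pair $(t,C)$ \emph{shared} if some field $k(\eta_{1,J},\eta_{2,l})$ with $J\ge t$ has a valuation whose center on $X_{1,t}$ is $C$, and whose center on $W$ is a prime divisor not dominating $X_2$. In Case I, we declare that no pair is shared.

\begin{claim}\label{shared}
For all sufficiently large $j$,
$$\sum_{(t,C)\ \mathrm{shared},\ t>j}(\deg C)\,d^{-t}\ge d^{-j}.$$
\end{claim}

\begin{proof}[Proof of Claim~\ref{shared}]
By (A1), we may take $j$ so large that each $D=f^t(C)$ with $t>j$ is not contained in $Z_1$ and, in Case II, is not an exception in Claim~\ref{badfibers}. Fix $J>j$ and $l\ge0$. Let $U$ and $U'$ be the normalizations of $W$ in
$$k(\eta_{1,j},\eta_{2,l},\dots,\eta_{m,l})\quad\text{and}\quad k(\eta_{1,J},\eta_{2,l},\dots,\eta_{m,l}).$$
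On $X_{1,J}$, let $R'$ be the sum of the divisors $(f^{J-t})^*C$ over the pairs with $j<t\le J$ that are not shared. It is part of the reduced divisor $R_{f^{J-j}}$.

Consider a point $w'\in U'$ that maps into $R'$, and let $w$ be its image in $W$. Outside a negligible subset of $W$, the following conditions hold:
\begin{itemize}
\item the maps $f^J$ and $f_i^l$ are local isomorphisms or folds over $p_1(w)$ and $p_i(w)$;
\item $p_1$ is smooth at $w$;
\item in Case I, each $f_i^l$ with $i\ge2$ is \'etale over $p_i(w)$;
\item in Case II, $p_2$ is smooth at $w$.
\end{itemize}
Assume these conditions. At the images of $w'$, the map $f^{J-j}$ is a fold, so $f^j$ is a local isomorphism. The equation of the branch divisor of this fold pulls back to a local coordinate $s$ at $w$.

The germ of $U$ below $w'$ is therefore either isomorphic to the germ of $W$, or, in Case II only, a double cover $v^2=s'$. Here $s'$ is a local coordinate at $w$ pulled back from $X_2$. In the latter situation $s'$ does not divide $s$, since otherwise a divisor of $U'$ through $w'$ above $\{s=0\}$ would show that one of the pairs occurring in $R'$ is shared. So in both situations the germ of $U$ is smooth, and on it $s$ defines a reduced divisor of multiplicity at most $2$.

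It follows that the germ of $U'$ at $w'$ is the normal hypersurface $u^2=s$ over $U$. It is smooth, or of the form $z_1z_2=q(y)$ with $q\ne0$. Such $cA$ singularities are canonical \cite[1.42]{Ko}. Moreover, near $w'$ the divisor $K_{U'/U}$ is the divisor of $u$, which is the pullback of $R'$.

Let $W_1\to U$ be a resolution that is an isomorphism over the smooth locus, and let $W_2$ be a resolution of $U'$ that maps to $W_1$. The divisor $K_{W_2/W_1}$ is effective. By the previous paragraph, its coefficient is at least that of the pullback of $R'$ along every prime divisor that does not map into the negligible set. Hence
$$0\ge\Ht(K_{W_2})\ge\Ht(K_{W_1})+\Ht(R').$$
The general fiber of $V$ over $\prod_{i\ge2}X_i$ has dimension less than $N$, so Lemma~\ref{adjoint}(a) gives
$$\Ht(K_{W_1})\ge-Nd^{-j}\lambda_1-\sum_{i\ge2}(N_i+1)d_i^{-l}\lambda_i.$$
Finally,
$$\Ht(R')=(N+1)(d^{-j}-d^{-J})\lambda_1-\sum_{(t,C)\ \mathrm{shared},\ j<t\le J}(\deg C)\,d^{-t}\lambda_1.$$
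The claim follows on letting $l$ and $J$ tend to infinity.
\end{proof}

Claim~\ref{shared} rules out Case I, so we are in Case II. Choose an integer $c$ with $d^c>N+1$. All pairs with $t>j+c$ together contribute at most $(N+1)d^{-j-c}<d^{-j}$ to the sum. So for every large $j$ there is a shared pair with $j<t\le j+c$. Thus, for some $C$, the set $T$ of all $t$ with $(t,C)$ shared has positive upper density.

Let $F_i$ be the algebraic closure of $k(\eta_{i,0})$ in $k(W)$. Since $\lambda_1,\lambda_2>0$, Proposition~\ref{cover} gives $j_0$ with $F_i\subset k(\eta_{i,j_0})$ for $i=1,2$; in particular both fields are unirational. Put $F=F_1\cap F_2$. For $t\in T$, choose a valuation $v_t$ as in the definition of a shared pair. Its center on $W$ is a prime divisor that is vertical for $F_1$ and for $F_2$. These divisors are distinct, because their images $f^t(C)$ in $X_1$ are distinct. By Lemma~\ref{picard}, $v_t$ is nontrivial on $F$ for all large $t\in T$. So the center $f^{t-j_0}(C)$ of $v_t$ on $X_{1,j_0}$ is vertical for $F$.

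By Lemma~\ref{fibration}, $F$ has transcendence degree $N$. Hence $\eta_{1,0}$ is algebraic over $k(\eta_{2,0})$; that is, $V$ is generically finite over $X_2$. Case II is symmetric in the two factors, so $V$ is also generically finite over $X_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
For $I\subset\{1,\dots,m\}$, let $V_I$ be the projection of $V$ to $\prod_{i\in I}X_i$. It satisfies the hypotheses of the theorem. Call $I$ dependent if $V_I\ne\prod_{i\in I}X_i$. Write $i\sim i'$ if the function fields of $X_i$ and $X_{i'}$ have the same algebraic closure in that of $V$. By Proposition~\ref{minimal}, every minimal dependent set is a pair $\{i,i'\}$ with $i\sim i'$. A set of representatives for $\sim$ is therefore not dependent. Comparing dimensions, we get $V=\prod_IV_I$, where $I$ runs over the equivalence classes. This proves (1).

For (2), we may assume that there is one class and that $m\ge2$. By Proposition~\ref{periodic}, there are positive integers $a_i$, with all $d_i^{a_i}$ equal, such that $(f_1^{a_1},f_i^{a_i})$ preserves $V_{\{1,i\}}$ for each $i\ge2$. Put $\Phi=(f_i^{a_i})_i$. The points of $V\cap\prod\cO_{f_i}(x_i)$ whose exponents are all large are dense in $V$. So for each $t$ there is an irreducible $V^{(t)}$ that satisfies the hypotheses of the theorem and has $\Phi^t(V^{(t)})=V$.

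By Proposition~\ref{periodic} again, $V^{(t)}_{\{1,i\}}$ is periodic under $(f_1^{a_1},f_i^{a_i})$. One of its iterates is the invariant variety $V_{\{1,i\}}$, so the two are equal. Hence each $V^{(t)}$ is one of the finitely many components of
$$\{z:(z_1,z_i)\in V_{\{1,i\}}\text{ for all }i\ge2\}$$
that dominate $X_1$. Thus $V^{(t)}=V^{(t')}$ for some $t<t'$, and $\Phi^{t'-t}(V)=V$.
\end{proof}

\section{Return sets}\label{returns}

Fakhruddin \cite{Fa} proves that a generic endomorphism of $\bP^N$ of degree at least $2$ has no preperiodic subvariety of dimension strictly between $0$ and $N$, and that every infinite subset of any of its orbits is Zariski dense.

\begin{lemma}\label{generic}
A generic endomorphism $f$ of $\bP^N$ of degree $d\ge2$ is admissible and simply ramified.
\end{lemma}

\begin{proof}
Let $N=1$. The space of maps with a marked critical point is irreducible, so if (A1) failed, then every critical point of every map of degree $d$ would be preperiodic. This is false. A finite totally invariant set consists of periodic critical points, so (A2) holds as well.

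Let $N\ge2$. Fakhruddin's theorem gives (A1), and shows that a failure of (A2) yields $j\ge1$ and a point $y$ with $f^{-j}(y)=\{y\}$. The existence of such a point is a closed condition on $f$ defined over $\Q$, so it would hold for all maps of degree $d$. It fails for the $N$th symmetric power of a rational function without exceptional points.

Reducedness of $R_{f^j}$ is an open condition defined over $\Q$, so we need only one example for each $j$. A general map $f_0$ has reduced ramification divisor $R$, because the determinant is a reduced polynomial and the first derivatives of the defining forms at a point can be prescribed freely. The maps $\gamma\circ f_0$ with $\gamma\in\PGL_{N+1}$ all have ramification divisor $R$. Given a point $y$ on a component $C$ of $R$, choose $z\ne z'$ in a fiber of $f_0$ that misses $R$. Choose $\gamma$ with $\gamma(f_0(y))=z$ and $\gamma(f_0(z))=z'$. The orbit of $y$ is then $y,z,z',z',\dots$, which never returns to $R$. Hence, for very general $\gamma$, no iterate of $\gamma\circ f_0$ maps a component of $R$ into $R$, and so $\gamma\circ f_0$ is simply ramified.
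\end{proof}

\begin{proof}[Proof of Theorem~\ref{return}]
The last assertion follows from the first, by Lemma~\ref{generic} and \cite{Fa}. We prove the first by induction on $m$. If some $x_i$ is preperiodic, split the values of $n_i$ into finitely many singletons and progressions on which $f_i^{n_i}(x_i)$ is constant, and apply the inductive hypothesis. So assume that all the orbits are infinite.

Replacing $V$ by the components of the closure of $V\cap\prod\cO_{f_i}(x_i)$, we may assume that $V$ is irreducible and that this intersection is dense. If $V$ does not dominate $X_i$, then its projection is a single point of $\cO_{f_i}(x_i)$. In that case $n_i$ is constant on $S(V)$, and the inductive hypothesis applies. Otherwise Theorem~\ref{structure} gives $S(V)=\prod_IS(V_I)$, and it remains to treat one class $I$. Suppose that $1\in I$, and put $\vec a=(a_i)_{i\in I}$.

We have $S(V_I)+\vec a\subset S(V_I)$. So each coset of $\Z\vec a$ that meets $S(V_I)$ does so in a set $\vec n+\N\vec a$. Suppose that $r$ distinct cosets meet $S(V_I)$ and have the same first coordinate modulo $a_1$. Adding multiples of $\vec a$, we find $r$ distinct elements of $S(V_I)$ with the same, arbitrarily large, first coordinate $n$. They give $r$ distinct points of $V_I$ over $f_1^n(x_1)$. For large $n$ this point avoids any given proper closed subset of $X_1$, so $r$ is at most the degree of $V_I\to X_1$. Thus only finitely many cosets occur, and the theorem follows.
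\end{proof}

\end{document}
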